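\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\baselinestretch}{1.1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newenvironment{remarks}{\par\medskip\noindent\textit{Remarks.}\begin{enumerate}}{\end{enumerate}}
\newenvironment{examples}{\par\medskip\noindent\textit{Examples.}\begin{enumerate}}{\end{enumerate}}
\newenvironment{items}{\begin{enumerate}\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}}{\end{enumerate}}

\newcommand{\QSL}{\mathit{QSL}}
\newcommand{\PF}{\operatorname{PF}}
\newcommand{\UPF}{\operatorname{UPF}}
\newcommand{\PM}{\operatorname{PM}}
\newcommand{\CV}{\operatorname{CV}}
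\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Hp}{(\mathrm{H}_p)}
\newcommand{\EE}{\mathbb{E}}

\title{Approximate identities in the $p$-analog of the Fourier--Stieltjes algebra and the $p$-approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\in(1,\infty)$ with $p\neq2$, and let $G$ be a locally compact group acting properly on a CAT(0) cube complex of arbitrary dimension. We show that the Fig\`a-Talamanca--Herz algebra $A_p(G)$ has an approximate identity in the unit ball of Runde's algebra $B_p(G)$. For $p=2$, only amenable groups have such an approximate identity. The same conclusion holds if the equivariant Hilbert space compression of $G$ exceeds $\frac1\pi\arccos|1-\frac2p|$. All these groups are $p$-weakly amenable with constant one. In particular, some finitely generated group has the $p$-approximation property for every $p\neq2$, but fails the approximation property and is not even exact. Moreover, the convolution operators on $L_p(G)$ are $p$-pseudomeasures for these groups, which include Thompson's groups, and the full $L_p$ group algebra maps injectively into the reduced one.
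\end{abstract}

\section*{Introduction}

By a theorem of H.\ Leptin (\cite{Lep}), the Fourier algebra $A(G)$ of a locally compact group $G$ has a bounded approximate identity precisely when $G$ is amenable. C.\ Herz proved the same for the Fig\`a-Talamanca--Herz algebras $A_p(G)$ with $p\in(1,\infty)$ (\cite{Her}). For $p=2$, it does not matter whether the bound is taken in $A(G)$ or in the Fourier--Stieltjes algebra $B(G)$, since the one sits isometrically inside the other (\cite{Eym}).

To get beyond amenable groups, one passes to the smaller norm of the Herz--Schur multipliers. This leads to \emph{weak amenability} (\cite{dCH}, \cite{CH}) and to the \emph{approximation property} (\cite{HK}). Their analogs for general $p$, \emph{$p$-weak amenability} and the \emph{$p$-approximation property}, are studied in \cite{ALR}, \cite{Ver}, \cite{DS}, and \cite{Chu}. They are the standard tool for Herz's question of whether every convolution operator on $L_p(G)$ is a $p$-pseudomeasure (\cite{Her}, \cite{Cow}, \cite{DS}, \cite{Ver}). The approximation property implies its $p$-analog, and simple Lie groups of higher rank with finite center fail the latter for every $p$ (\cite{Ver}). As recorded in \cite[Section 3]{DS}, no group was known to have the $p$-approximation property for some $p$ without having the approximation property.

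In \cite{Run}, V.\ Runde introduced a $p$-analog $B_p(G)$ of the Fourier--Stieltjes algebra. It contains $A_p(G)$ contractively, and isometrically if $G$ is amenable. Its norm lies between that of $A_p(G)$ and the $p$-Herz--Schur norm. For which groups does $A_p(G)$ have an approximate identity that is bounded in $B_p(G)$?

The case $p=2$ suggests that these are just the amenable groups. We show that, for every $p\neq2$, they include all groups that act properly on a CAT(0) cube complex, with no restriction on its dimension. They also include all compactly generated groups whose equivariant Hilbert space compression exceeds $\frac1\pi\arccos|1-\frac2p|$ (Theorem \ref{main} and Corollary \ref{geom}). For $p\neq2$ and $G$ in either class, we obtain the following:
\begin{itemize}
\item $G$ is $p$-weakly amenable with constant one. Hence, there is a finitely generated group that has the $p$-approximation property exactly when $p\neq2$; it is not even exact.
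\item Every convolution operator on $L_p(G)$ is a $p$-pseudomeasure. This covers Thompson's groups $F$, $T$, and $V$.
\item The canonical map from the full $L_p$ group algebra of $G$ to the reduced one is injective, and it is onto only if $G$ is amenable. For $p=2$, it is always onto, and injective only if $G$ is amenable.
\item $A_p(G)$ is weak$^\ast$ dense in $B_p(G)$, and it is closed in $B_p(G)$ only if $G$ is amenable.
\item If $G$ is discrete, then all ghosts in its $\ell_p$ uniform Roe algebra are compact.
\end{itemize}

In the other direction, the approximate identities we construct can exist only if $G$ has the Haagerup property (Proposition \ref{converse}). We do not know whether that property alone is sufficient.

The closest earlier result is due to E.\ Guentner and N.\ Higson (\cite{GH}) and to N.\ Mizuta (\cite{Miz}): groups acting properly on \emph{finite-dimensional} CAT(0) cube complexes are weakly amenable. That theorem is false in infinite dimensions. We borrow from \cite{dCH}, \cite{PS}, \cite{Val}, and \cite{GH} the idea of continuing the functions $e^{-t\psi}$, with $\psi$ of negative type, to complex $t$. In those papers, the continuation comes from uniformly bounded representations that have to be built for the geometry at hand. Our point is that, for $p\neq2$, \emph{isometric} representations on $L_p$-spaces provide it for every $\psi$, in a sector that depends only on $p$. The representations come from non-singular Gaussian actions (\cite{AIM}).

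\section{Coefficient functions of representations on $L_p$-spaces}

Throughout, $G$ is a locally compact group with a fixed left Haar measure, and $p,p'\in(1,\infty)$ satisfy $\frac1p+\frac1{p'}=1$. A \emph{representation} of $G$ is a strongly continuous homomorphism $\pi$ into the invertible isometries of a complex Banach space $E$. Its \emph{coefficient functions} are those of the form $\langle\pi(\cdot)\xi,\phi\rangle$ with $\xi\in E$ and $\phi\in E^\ast$.

We follow the conventions of \cite{Run}. Thus $A_p(G)$ consists of the sums $\sum_n\langle\lambda_{p'}(\cdot)\xi_n,\phi_n\rangle$ with $\sum_n\|\xi_n\|\|\phi_n\|<\infty$, where $\lambda_{p'}$ is the left regular representation on $L_{p'}(G)$. The algebra $B_p(G)$ consists of the coefficient functions of representations on $\QSL_{p'}$-spaces, i.e., on quotients of subspaces of $L_{p'}$-spaces. We shall use the following facts.
\begin{itemize}
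\item[(F1)] $B_p(G)$ is a Banach algebra containing $A_p(G)$ contractively, and a coefficient function $\langle\pi(\cdot)\xi,\phi\rangle$ has norm at most $\|\xi\|\|\phi\|$ in it (\cite[Section 4]{Run}).
\item[(F2)] For $f\in B_p(G)$ and $u\in A_p(G)$, we have $fu\in A_p(G)$ and $\|fu\|_{A_p(G)}\leq\|f\|_{B_p(G)}\|u\|_{A_p(G)}$ (\cite[Section 5]{Run}).
\item[(F3)] $A_p(G)$ is a regular Banach algebra in which the compactly supported functions are dense. It has a bounded approximate identity if and only if $G$ is amenable (\cite{Her}).
\end{itemize}
By (F2) and regularity, the compactly supported functions in $B_p(G)$ belong to $A_p(G)$.

Our constructions do not need subspaces or quotients.

\begin{definition}
We write $S_p(G)$ for the set of all functions $\langle\pi(\cdot)\xi,\phi\rangle$, where $\pi$ is a representation of $G$ on an $L_{p'}$-space and $\|\xi\|,\|\phi\|\leq1$.
\end{definition}

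\begin{remarks}
\item $S_p(G)$ is contained in the unit ball of $B_p(G)$.
\item Taking $\ell_{p'}$-direct sums of representations shows that $S_p(G)$ is absolutely convex. Taking tensor products, which act on $L_{p'}(X,L_{p'}(Y))$, shows that it is closed under pointwise products (\cite[Section 3]{Run}).
\item If $f\in S_p(G)$, then $x\mapsto f(x^{-1})$ is a coefficient function of the contragredient representation and lies in $S_{p'}(G)$.
\end{remarks}

\begin{definition}
We say that $G$ has \emph{property $\Hp$} if there is a net of compactly supported functions in $S_p(G)$ that converges to $1$ uniformly on compact sets.
\end{definition}

By the third remark, $\Hp$ and $(\mathrm H_{p'})$ are equivalent. The next lemma relaxes the condition on the supports and produces an approximate identity. Its smoothing device is the customary one (compare \cite{CH}, \cite{HK}).

\begin{lemma}\label{smooth}
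Suppose that a net $(f_\alpha)_\alpha$ in $S_p(G)\cap L_1(G)$ converges to $1$ uniformly on compact sets. Then $G$ has property $\Hp$, and $A_p(G)$ has an approximate identity consisting of compactly supported functions in $S_p(G)$.
\end{lemma}

\begin{proof}
Choose a continuous function $h\geq0$ with compact support such that $k:=\langle\lambda_{p'}(\cdot)h,h\rangle$ has integral one. Put
\[
  g_\alpha(x):=\int_G f_\alpha(xy)k(y)\,dy=\int_G f_\alpha(y)k(x^{-1}y)\,dy\qquad(x\in G).
\]
If $f_\alpha=\langle\pi(\cdot)\xi,\phi\rangle$, then $g_\alpha=\langle\pi(\cdot)\pi(k)\xi,\phi\rangle$. Hence $g_\alpha\in S_p(G)$. Clearly, $g_\alpha\to1$ uniformly on compact sets.

Let $k_y(x):=k(x^{-1}y)=\langle\lambda_{p'}(x)h,\lambda_p(y)h\rangle$. The map $y\mapsto k_y$ is bounded and continuous from $G$ into $A_p(G)$. If $u\in A_p(G)$ has compact support and $C:=(\supp u)(\supp k)$, then
\[
  g_\alpha u-u=\int_C(f_\alpha(y)-1)\,uk_y\,dy
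\]
as a Bochner integral in $A_p(G)$. Therefore $\|g_\alpha u-u\|_{A_p(G)}\to0$. By (F2) and (F3), this holds for all $u\in A_p(G)$.

It remains to cut down the supports. Being bounded and integrable, $f_\alpha$ lies in $L_p(G)$, and $g_\alpha=\langle\lambda_{p'}(\cdot)k,f_\alpha\rangle$. Given $\epsilon>0$, choose a compact set $K$ with $\|k\|_{p'}\|f_\alpha1_{G\setminus K}\|_p\leq\epsilon$. The function $\langle\lambda_{p'}(\cdot)k,f_\alpha1_K\rangle$ has compact support and lies in $g_\alpha+\epsilon S_p(G)$. Dividing it by $1+\epsilon$, we get a compactly supported $e_{\alpha,\epsilon}\in S_p(G)$ with $\|e_{\alpha,\epsilon}-g_\alpha\|_{B_p(G)}\leq2\epsilon$. The net $(e_{\alpha,\epsilon})$ has the required properties.
\end{proof}

\begin{remark}
The norms of $A(G)$ and $B(G)$ agree on $A(G)$. By Lemma \ref{smooth} and Leptin's theorem, $(\mathrm H_2)$ therefore implies amenability. Conversely, F\o lner sets show that amenable groups have $\Hp$ for all $p$.
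\end{remark}

\section{Functions of negative type and $B_p(G)$}

\begin{definition}
A function $\psi\colon G\to[0,\infty)$ is \emph{of negative type} if $\psi(x)=\|b(x)\|^2$ for $x\in G$. Here, $b$ is a continuous map into a real Hilbert space $\mathfrak H$ such that
\[
  b(xy)=b(x)+\sigma(x)b(y)\qquad(x,y\in G)
\]
for some strongly continuous orthogonal representation $\sigma$ on $\mathfrak H$; such a map is called a \emph{cocycle}. We call $\psi$ \emph{proper} if $\{\psi\leq R\}$ is compact for each $R$.
\end{definition}

A $\sigma$-compact group has the \emph{Haagerup property} if it carries a proper function of negative type (\cite{CCJJV}).

\begin{example}
Let $G$ act on a CAT(0) cube complex by automorphisms, with open vertex stabilizers. Let $d$ be the edge-path metric. For a vertex $v$, let $A_v$ be the set of half-spaces containing $v$. Then $b(x):=1_{A_{xv}}-1_{A_v}$ is a cocycle with values in the $\ell_2$-space over the half-spaces, and $\psi(x)=2d(v,xv)$ (\cite{NR}). We call the action \emph{proper} if this integer-valued function is proper.
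\end{example}

For $\theta\in(0,\frac\pi2)$, let $\Sigma_\theta:=\{re^{i\vartheta}:r\geq0,\,|\vartheta|\leq\theta\}$. For a complex Borel measure $m$ on $\Sigma_\theta$, let
\[
  \mathcal Lm(s):=\int_{\Sigma_\theta}e^{-\zeta s}\,dm(\zeta)\qquad(s\geq0).
\]
The angle we are concerned with is
\[
  \theta_p:=\arcsin\left|1-\frac2p\right|.
\]
It is positive if and only if $p\neq2$, and it tends to $\frac\pi2$ as $p$ tends to $1$ or $\infty$. It is familiar from the theory of symmetric Markov semigroups on $L_p$ (\cite{LP}).

\begin{proposition}\label{sector}
Let $p\neq2$, let $\psi$ be a function of negative type on $G$, and let $m$ be a complex Borel measure on $\Sigma_{\theta_p}$ with $\|m\|\leq1$. Then $(\mathcal Lm)\circ\psi\in S_p(G)$.
\end{proposition}

\begin{proof}
Let $\mathfrak H$, $\sigma$, and $b$ be as in the definition. Let $(W(h))_{h\in\mathfrak H}$ be a centered Gaussian process with $\EE[W(h)W(h')]=\langle h,h'\rangle$, defined on a probability space $(\Omega,\mathbb P)$ whose $\sigma$-algebra it generates. Fix $\kappa\geq0$, and put
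\[
  D_x:=\exp\left(\kappa W(b(x))-\tfrac12\kappa^2\psi(x)\right)\qquad(x\in G).
\]
By the Cameron--Martin formula (\cite[Chapter 14]{Jan}), the variables
\[
  \tau_xW(h):=W(\sigma(x)h)-\kappa\langle\sigma(x)h,b(x)\rangle\qquad(h\in\mathfrak H)
\]
have the same joint distribution under $D_x\mathbb P$ as the variables $W(h)$ have under $\mathbb P$. They also generate the $\sigma$-algebra. Substitution thus extends $\tau_x$ to an automorphism of the algebra of measurable functions modulo null functions. This automorphism commutes with the application of Borel functions, and $\EE[D_x\tau_x\xi]=\EE[\xi]$ for $\xi\geq0$. From the cocycle identity, we get $\tau_x\tau_y=\tau_{xy}$, as well as
\begin{align*}
  \log(D_x\tau_xD_y)&=\kappa W\big(b(x)+\sigma(x)b(y)\big)-\kappa^2\langle\sigma(x)b(y),b(x)\rangle-\tfrac12\kappa^2\big(\psi(x)+\psi(y)\big)\\
  &=\log D_{xy}.
\end{align*}

Let $t\in\mathbb R$ and $z:=\frac1{p'}+it$. Since $|D_x^z|^{p'}=D_x$, the formula
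\[
  \pi_{\kappa,t}(x)\xi:=D_x^z\,\tau_x\xi\qquad(x\in G,\,\xi\in L_{p'}(\Omega))
\]
defines a homomorphism of $G$ into the invertible isometries of $L_{p'}(\Omega)$. If $\xi=e^{iW(h)}$, then $\pi_{\kappa,t}(x)\xi$ has the form $\exp(W(h_1)+iW(h_2)+c)$, where $h_1,h_2\in\mathfrak H$ and $c\in\mathbb C$ depend continuously on $(x,\kappa,t)$. Such $\xi$ span a dense subspace. Hence $(x,\kappa,t)\mapsto\pi_{\kappa,t}(x)\xi$ is norm continuous for every $\xi\in L_{p'}(\Omega)$. Furthermore,
\[
  \langle\pi_{\kappa,t}(x)1,1\rangle=\EE[D_x^z]=\exp\left(\tfrac12\kappa^2(z^2-z)\psi(x)\right)=e^{-\zeta(\kappa,t)\psi(x)},
\]
where, with $t_0:=(pp')^{-1/2}$,
\[
  \zeta(\kappa,t):=\frac{\kappa^2}2z(1-z)=\frac{\kappa^2}2\left(t_0^2+t^2+it\left(\frac2p-1\right)\right).
\]

The function $t/(t_0^2+t^2)$ increases strictly on $[-t_0,t_0]$, from $-1/(2t_0)$ to $1/(2t_0)$. Since $\cos\theta_p=2t_0$, we have $\tan\theta_p=|1-\frac2p|/(2t_0)$. It follows that $\zeta$ maps $P:=[0,\infty)\times[-t_0,t_0]$ onto $\Sigma_{\theta_p}$, and that it maps $(0,\infty)\times[-t_0,t_0]$ homeomorphically onto $\Sigma_{\theta_p}\setminus\{0\}$. Thus $m$ is the image under $\zeta$ of a measure $\mu$ on $P$ with $\|\mu\|\leq1$.

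Let $G$ act on the $L_{p'}$-space $L_{p'}(P,|\mu|;L_{p'}(\Omega))$ through $\pi_{\kappa,t}$ in the fiber over $(\kappa,t)$. By the joint continuity established above, this is a representation. Its coefficient function for the constant vector $1$ and the functional given by $d\mu/d|\mu|$ is $(\mathcal Lm)\circ\psi$. Both the vector and the functional have norm at most one.
\end{proof}

\section{Groups with property $\Hp$}

In view of Lemma \ref{smooth} and Proposition \ref{sector}, we need measures on a sector whose Laplace transforms are close to $1$ on a long interval and very small afterwards. We give two constructions. Both work however narrow the sector is.

\begin{lemma}\label{fejer}
Let $\theta\in(0,\frac\pi2)$. There are probability measures $m_1,m_2,\ldots$ on $\Sigma_\theta$ such that, for each integer $k\geq0$,
\[
  \mathcal Lm_n(k)=0\quad\text{if }k>n\qquad\text{and}\qquad\lim_{n\to\infty}\mathcal Lm_n(k)=1.
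\]
\end{lemma}

\begin{proof}
Let $\delta:=e^{-\pi/\tan\theta}$. Choose $a\in(0,1)$ so small that $2^a-1\leq\frac\delta2$ and $a\pi\leq\frac\delta2\sin\theta$. The function
\[
  w(u):=1-(1-u)^a\qquad(|u|\leq1)
\]
belongs to the disc algebra, vanishes only at $0$, and satisfies $w(1)=1$. We claim that $-\Log w(u)\in\Sigma_\theta$ for $|u|=1$, where $\Log$ is the principal branch.

Write $w(u)=1-\rho e^{i\vartheta}$ with $0\leq\rho\leq2^a$ and $|\vartheta|\leq a\pi/2$. If $\rho>1-\frac\delta2$, then $|w(u)|\leq|1-\rho|+\rho|\vartheta|\leq\delta$. In this case, $-\Log w(u)$ has real part at least $\pi/\tan\theta$ and imaginary part of modulus at most $\pi$, so it lies in $\Sigma_\theta$. If $\rho\leq1-\frac\delta2$, we use the formula
\[
  -\Log w(u)=\int_0^\rho\frac{dr}{e^{-i\vartheta}-r}.
\]
The denominator is within $|\vartheta|\leq\frac\delta2\sin\theta$ of the real number $1-r\geq\frac\delta2$. The integrand therefore takes its values in the convex cone $\Sigma_\theta$, and the claim follows.

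Let $K_n$ be the Fej\'er kernel of degree $n$. Let $m_n$ be the image of the probability measure $\frac1{2\pi}K_n(t)\,dt$ on $[-\pi,\pi]$ under $t\mapsto-\Log w(e^{it})$. Then
\[
  \mathcal Lm_n(k)=\frac1{2\pi}\int_{-\pi}^\pi w(e^{it})^kK_n(t)\,dt.
\]
The Taylor series of $w^k$ starts in degree $k$, so the integral vanishes for $k>n$. By Fej\'er's theorem, it tends to $w(1)^k=1$ as $n\to\infty$.
\end{proof}

The second construction is a Cauchy integral with a damping factor, in the manner of Carleman.

\begin{lemma}\label{carleman}
Let $\theta\in(0,\frac\pi2)$, let $0<\beta<\pi/(\pi-2\theta)$, and let $t,\epsilon>0$. There is a complex measure $m$ on $\Sigma_\theta$ such that $\|m-\delta_t\|\leq\epsilon$ and $\mathcal Lm(s)=O(\exp(-s^\beta))$ as $s\to\infty$.
\end{lemma}

\begin{proof}
Choose $\gamma$ slightly larger than $\pi/(2\theta)$, so that $\cos\gamma\theta<0$ and $\gamma/(\gamma-1)>\beta$. For $A>0$, let
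\[
  H(\zeta):=\frac{\exp\left(A(\zeta^\gamma-t^\gamma)\right)}{2\pi i\,(\zeta-t)}.
\]
For $R\geq0$, let $\Gamma_R$ be the boundary of $\{\zeta\in\Sigma_\theta:|\zeta|\geq R\}$, oriented from the lower ray to the upper one. We have
\[
  \int_{\Gamma_0}|H(\zeta)|\,|d\zeta|\leq\frac1{\pi t\sin\theta}\int_0^\infty\exp(Ar^\gamma\cos\gamma\theta)\,dr.
\]
Fix $A$ so large that the right hand side is at most $\epsilon$. Let $m$ be the sum of $\delta_t$ and the measure $H(\zeta)\,d\zeta$ on $\Gamma_0$.

For $R\geq2t$, the residue theorem gives
\[
  \mathcal Lm(s)=\int_{\Gamma_R}e^{-\zeta s}H(\zeta)\,d\zeta.
\]
On $\Gamma_R$, we have $\operatorname{Re}\zeta\geq R\cos\theta$. The circular part of $\Gamma_R$ has length at most $\pi R$, and $|H|\leq\exp(AR^\gamma)/(\pi R)$ there. Hence
\[
  |\mathcal Lm(s)|\leq(1+\epsilon)\exp(AR^\gamma-Rs\cos\theta).
\]
For large $s$, we may choose $R$ such that $AR^{\gamma-1}=\frac12s\cos\theta$. The exponent then equals $-cs^{\gamma/(\gamma-1)}$ with a constant $c>0$.
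\end{proof}

We can now prove the main result. Here $|\cdot|$ denotes Haar measure.

\begin{theorem}\label{main}
Let $G$ be a locally compact group, and let $p\in(1,\infty)$ with $p\neq2$. Suppose that $G$ carries a function $\psi$ of negative type satisfying one of the following conditions:
\begin{itemize}
\item[\textup{(a)}] $\psi$ is proper and integer-valued;
\item[\textup{(b)}] there are $C>0$ and $0<\beta<\pi/(\pi-2\theta_p)$ such that $|\{\psi\leq R\}|\leq\exp(CR^\beta)$ for all $R\geq1$.
\end{itemize}
Then $G$ has property $\Hp$. In particular, $A_p(G)$ has an approximate identity $(e_\alpha)_\alpha$ of compactly supported functions with $\|e_\alpha\|_{B_p(G)}\leq1$.
\end{theorem}

\begin{proof}
Assume (a), and take $m_n$ from Lemma \ref{fejer} with $\theta=\theta_p$. By Proposition \ref{sector}, the function $(\mathcal Lm_n)\circ\psi$ lies in $S_p(G)$. It is supported in the compact set $\{\psi\leq n\}$. On any compact set, $\psi$ takes only finitely many values, so that $(\mathcal Lm_n)\circ\psi\to1$ uniformly there.

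Assume (b). Choose $\beta'$ with $\beta<\beta'<\pi/(\pi-2\theta_p)$. Apply Lemma \ref{carleman} with $\theta=\theta_p$, with the exponent $\beta'$, and with $t=\epsilon=\frac1n$, and call the resulting measure $m_n$. By Proposition \ref{sector},
\[
  f_n:=\left(1+\tfrac1n\right)^{-1}(\mathcal Lm_n)\circ\psi
\]
lies in $S_p(G)$. It is integrable because $\sum_{j\geq0}\exp(C(j+1)^\beta-j^{\beta'})<\infty$. Since $|\mathcal Lm_n(s)-e^{-s/n}|\leq\frac1n$ for all $s\geq0$, we have $f_n\to1$ uniformly on compact sets.

In both cases, Lemma \ref{smooth} completes the proof.
\end{proof}

Let $G$ be compactly generated, with word length $\ell$. Its \emph{equivariant Hilbert space compression} is the supremum of those $\alpha\geq0$ for which some cocycle $b$ satisfies $\|b(x)\|\geq\ell(x)^\alpha$ whenever $\ell(x)$ is large.

\begin{corollary}\label{geom}
Let $p\neq2$. A locally compact group $G$ has property $\Hp$ in each of the following cases:
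\begin{items}
\item $G$ acts properly on a CAT(0) cube complex;
\item $G$ is compactly generated, and its equivariant Hilbert space compression exceeds $\frac1\pi\arccos|1-\frac2p|$.
\end{items}
\end{corollary}

\begin{proof}
In case (i), the example in Section 2 gives condition (a). In case (ii), choose a cocycle $b$ that realizes an exponent
\[
  \alpha>\frac1\pi\arccos\left|1-\frac2p\right|=\frac{\pi-2\theta_p}{2\pi}.
\]
Word balls grow at most exponentially. Hence $\psi:=\|b\|^2$ satisfies (b) with $\beta=1/(2\alpha)$.
\end{proof}

\begin{remark}
At $p=2$, the threshold in (ii) is $\frac12$. The statement then becomes the theorem of E.\ Guentner and J.\ Kaminker that equivariant compression greater than $\frac12$ forces amenability (\cite{GK}). The threshold tends to $0$ as $p$ tends to $1$ or $\infty$. So every compactly generated group of positive equivariant compression has $\Hp$ for all large $p$.
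\end{remark}

\begin{examples}
\item Free groups act properly on trees. Thompson's groups $F$, $T$, and $V$ act properly on CAT(0) cube complexes (\cite{Far}).
\item The wreath product $(\mathbb Z/2\mathbb Z)\wr\mathbb F_2$ acts properly on a space with walls (\cite{CSV}), and counting walls gives a function as in (a). This group is not weakly amenable (\cite{Oza}).
\item D.\ Osajda has constructed finitely generated groups that act properly on CAT(0) cube complexes and do not have property A, i.e., are not exact (\cite{Osa}).
\item On $SO(n,1)$ and $SU(n,1)$, the displacement of a base point in the symmetric space is of negative type (\cite{FH}). It satisfies (b) with $\beta=1$. These groups therefore have $\Hp$ for all $p\neq2$.
\end{examples}

Some hypothesis of the kind made in Theorem \ref{main} is necessary. The following is proved by the usual argument with the Mazur map (compare \cite{Now}, \cite{BFGM}).

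\begin{proposition}\label{converse}
Let $p\neq2$. A $\sigma$-compact group with property $\Hp$ has the Haagerup property.
\end{proposition}

\begin{proof}
Let $C\ni e$ be compact, and let $\delta\in(0,\frac12)$. Choose a compactly supported $f=\langle\pi(\cdot)\xi,\phi\rangle\in S_p(G)$ with $|f-1|\leq\delta$ on $C$. We may suppose that $\|\xi\|=1$ and $\|\phi\|\leq1$. For $x\in C$, we have $\|\pi(x)\xi+\xi\|\geq2-2\delta$. By uniform convexity, $\|\pi(x)\xi-\xi\|$ is small on $C$ if $\delta$ is small. For $x\notin\supp f$, we have $\|\pi(x)\xi-\xi\|\geq|f(e)|\geq\frac12$.

Isometries of $L_{p'}$-spaces preserve disjointness, and the orbit of $\xi$ is separable. We may thus suppose that the underlying measure space is $\sigma$-finite. The Mazur map $M\eta:=\operatorname{sgn}(\eta)|\eta|^{p'/2}$ is a uniform homeomorphism between the unit spheres of $L_{p'}$ and $L_2$, with moduli depending only on $p$. By the Banach--Lamperti theorem, $M\pi(\cdot)M^{-1}$ is a unitary representation (\cite[Section 4]{BFGM}).

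Let $(C_n)_n$ be an increasing sequence of compact sets whose interiors cover $G$. By the above, there are $c>0$, unitary representations $\sigma_n$, and unit vectors $\eta_n$ such that $\|\sigma_n(x)\eta_n-\eta_n\|$ is at most $2^{-n}$ on $C_n$ and at least $c$ outside some compact set. Then $x\mapsto\sum_n\|\sigma_n(x)\eta_n-\eta_n\|^2$ is a proper function of negative type.
\end{proof}

\section{$B_p(G)$ and the $p$-pseudofunctions}

Three completions of $L_1(G)$ are associated with $p'$. The algebra $\PF_{p'}(G)$ of pseudofunctions, or reduced group algebra, is the completion in the norm $\|\lambda_{p'}(k)\|$. The algebra $\UPF_{p'}(G)$ is the completion in the norm $\sup_\pi\|\pi(k)\|$, where $\pi$ runs through the representations on $\QSL_{p'}$-spaces. If only $L_{p'}$-spaces are admitted, one gets the full group algebra $F^{p'}(G)$ of \cite{GT}. By \cite[Section 6]{Run}, the pairing $\langle k,f\rangle:=\int_Gk(x)f(x)\,dx$ identifies $B_p(G)$ isometrically with $\UPF_{p'}(G)^\ast$.

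The identity on $L_1(G)$ extends to contractive homomorphisms from $\UPF_{p'}(G)$ and $F^{p'}(G)$ to $\PF_{p'}(G)$, both with dense range. They are isomorphisms for amenable $G$ (\cite{Run}, \cite{GT}). For $p=2$, both are the quotient map from the full onto the reduced group $C^\ast$-algebra.

\begin{theorem}\label{dual}
Let $G$ have property $\Hp$. Then:
\begin{items}
\item The compactly supported functions in the unit ball of $B_p(G)$ are weak$^\ast$ dense in that ball.
\item The canonical maps from $\UPF_{p'}(G)$ and $F^{p'}(G)$ to $\PF_{p'}(G)$ are injective.
\item If $G$ is not amenable, then neither map is onto, and $A_p(G)$ is not closed in $B_p(G)$.
\end{items}
\end{theorem}

\begin{proof}
Let $(e_\alpha)_\alpha$ be a net as in the definition of $\Hp$. Let $\mathfrak A$ be $\UPF_{p'}(G)$ or $F^{p'}(G)$, and accordingly let $\mathcal S$ be the unit ball of $B_p(G)$ or the set $S_p(G)$. The elements of $\mathcal S$ define functionals on $\mathfrak A$ of norm at most one, and
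\begin{equation}\label{norming}
  \|a\|=\sup_{f\in\mathcal S}|\langle a,f\rangle|\qquad(a\in\mathfrak A).
\end{equation}
For $f\in\mathcal S$, the functions $fe_\alpha$ belong to $\mathcal S$, have compact support, and converge to $f$ uniformly on compact sets. Thus $\langle a,fe_\alpha\rangle\to\langle a,f\rangle$, first for $a\in L_1(G)$ and then, by density, for all $a\in\mathfrak A$. This proves (i).

Let $\iota\colon\mathfrak A\to\PF_{p'}(G)$ be the canonical map. Since $fe_\alpha\in A_p(G)$, we have
\[
  |\langle a,fe_\alpha\rangle|\leq\|\iota(a)\|\,\|fe_\alpha\|_{A_p(G)}
\]
for $a\in L_1(G)$, and hence for all $a\in\mathfrak A$. If $\iota(a)=0$, it follows that $\langle a,f\rangle=0$ for every $f\in\mathcal S$. Then $a=0$ by (\ref{norming}), which proves (ii).

Suppose that $\iota$ is onto. By (ii), it has a bounded inverse. The trivial representation then yields a constant $C$ with $|\int_Gk|\leq C\|\lambda_{p'}(k)\|$ for all $k\in L_1(G)$. Applying this to convolution powers, we see that $\|\lambda_{p'}(k)\|=1$ for every probability density $k$. This is one of the classical characterizations of amenability (\cite{Pie}).

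Finally, suppose that $A_p(G)$ is closed in $B_p(G)$. The two norms are then equivalent on $A_p(G)$, so the approximate identity of Lemma \ref{smooth} is bounded in $A_p(G)$. By (F3), $G$ is amenable.
\end{proof}

\begin{remarks}
\item For $p\neq2$, the theorem applies already to the free group on two generators. The full $L_p$ group algebra of this group is thus, algebraically, a proper dense subalgebra of the reduced one.
\item Assertion (ii) does not hold for all groups. If $G$ is an infinite discrete group with Kazhdan's property (T), then $F^{p'}(G)$ contains a Kazhdan projection (\cite{BFGM}, \cite{DN}), and this projection vanishes in the regular representation.
\end{remarks}

\section{The $p$-approximation property}

A function $f$ on $G$ is a \emph{$p$-Herz--Schur multiplier} if
\[
  f(xy^{-1})=\langle\Xi(y),\Phi(x)\rangle\qquad(x,y\in G),
\]
where $\Xi$ and $\Phi$ are bounded continuous maps from $G$ into a $\QSL_{p'}$-space and its dual, respectively. Its norm is the infimum of $\|\Xi\|_\infty\|\Phi\|_\infty$. These functions are the $p$-completely bounded multipliers of $A_p(G)$ (\cite{Daw}). They form a dual space, whose predual is a completion of $L_1(G)$ (see \cite{ALR}, \cite{Ver}).

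The group $G$ is \emph{$p$-weakly amenable with constant $C$} if some net in $A_p(G)$, of Herz--Schur norm at most $C$, converges to $1$ uniformly on compact sets. It has the \emph{$p$-approximation property} if $1$ lies in the weak$^\ast$ closure of $A_p(G)$. For $p=2$, these are weak amenability and the approximation property. Some authors interchange $p$ and $p'$ in these definitions. This does not affect our statements because $\Hp$ and $(\mathrm H_{p'})$ are equivalent.

We write $\CV_p(G)$ for the algebra of bounded operators on $L_p(G)$ that commute with right translations. The algebra $\PM_p(G)$ of \emph{$p$-pseudomeasures} is the weak$^\ast$ closed linear span of the left translations.

\begin{theorem}\label{pap}
Let $G$ have property $\Hp$. Then $G$ is $p$-weakly amenable with constant one, it has the $p$-approximation property, and $\CV_p(G)=\PM_p(G)$.
\end{theorem}

\begin{proof}
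Let $f=\langle\pi(\cdot)\xi,\phi\rangle\in S_p(G)$. Taking $\Xi(y):=\pi(y^{-1})\xi$ and $\Phi(x):=\pi(x)^\ast\phi$, we see that $f$ has Herz--Schur norm at most one. The net in the definition of $\Hp$ lies in $A_p(G)$, so the first assertion follows. This net is bounded and converges to $1$ against every element of $L_1(G)$. It therefore converges to $1$ in the weak$^\ast$ topology. Lastly, $\CV_p(G)=\PM_p(G)$ holds for every $p$-weakly amenable group by \cite[end of Section 2]{DS}.
\end{proof}

\begin{corollary}\label{separate}
\begin{items}
\item There is a finitely generated group that is $p$-weakly amenable with constant one for every $p\neq2$, but is not exact and does not have the approximation property.
\item The group $(\mathbb Z/2\mathbb Z)\wr\mathbb F_2$ is $p$-weakly amenable if and only if $p\neq2$.
\item If $G$ acts properly on a CAT(0) cube complex, then $\CV_p(G)=\PM_p(G)$ for all $p\in(1,\infty)$. In particular, this holds for Thompson's groups $F$, $T$, and $V$.
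\end{items}
\end{corollary}

\begin{proof}
Combine Theorems \ref{main} and \ref{pap} with the examples in Section 3. For (i), take one of Osajda's groups, and recall that discrete groups with the approximation property are exact (\cite{HK}, \cite[Section 12.4]{BO}). The case $p=2$ of (iii) is the commutation theorem for the group von Neumann algebra.
\end{proof}

We end with two consequences for a discrete group $G$. A bounded operator $T=[T_{x,y}]$ on $\ell_p(G)$ has \emph{finite propagation} if $T_{x,y}=0$ unless $xy^{-1}$ lies in some fixed finite set. The norm closure of these operators is the \emph{$\ell_p$ uniform Roe algebra} of $G$. An element of this algebra is a \emph{ghost} if its matrix entries vanish at infinity on $G\times G$.

\begin{proposition}\label{ghost}
Let $G$ be a discrete group with property $\Hp$. Then:
\begin{items}
\item The Banach spaces $A_p(G)$, $\PF_{p'}(G)$, and $\UPF_{p'}(G)$ have the metric approximation property.
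\item Every ghost in the $\ell_p$ uniform Roe algebra of $G$ is compact.
\end{items}
\end{proposition}

\begin{proof}
Let $(e_\alpha)_\alpha$ be a net of finitely supported functions in $S_p(G)$ that tends to $1$ pointwise. Multiplication by $e_\alpha$ is contractive on $A_p(G)$ and on $B_p(G)$. The unit balls of these spaces norm $\PF_{p'}(G)$ and $\UPF_{p'}(G)$, respectively, so it is contractive on those algebras as well. These operators have finite rank and converge to the identity on the finitely supported functions, which are dense in all three spaces. This proves (i).

For (ii), we use $(\mathrm H_{p'})$ and choose the net in $S_{p'}(G)$ instead. Write $e_\alpha=\langle\pi(\cdot)\xi,\phi\rangle$, where $\pi$ acts on an $L_p$-space $E$ and $\|\xi\|,\|\phi\|\leq1$. Define contractions $U\colon\ell_p(G)\to\ell_p(G,E)$ and $V\colon\ell_p(G,E)\to\ell_p(G)$ by
\[
  (U\eta)(y):=\eta(y)\pi(y^{-1})\xi\qquad\text{and}\qquad(V\omega)(x):=\langle\pi(x)\omega(x),\phi\rangle.
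\]
Then $M_\alpha T:=V(T\otimes\mathrm{id}_E)U$ has the entries $e_\alpha(xy^{-1})T_{x,y}$. Since $E$ is an $L_p$-space, $\|M_\alpha T\|\leq\|T\|$.

An operator of finite propagation is a finite sum $T=\sum_gT_g\lambda_p(g)$ with bounded diagonal operators $T_g$. For such $T$, we have $M_\alpha T=\sum_ge_\alpha(g)T_g\lambda_p(g)\to T$ in norm. Hence $M_\alpha T\to T$ in norm for all $T$ in the uniform Roe algebra. If $T$ is a ghost, then $M_\alpha T$ is a finite sum of the above form whose diagonal factors have entries in $c_0(G)$. So $M_\alpha T$ is compact, and therefore $T$ is compact.
\end{proof}

\begin{remarks}
\item For $p=2$ and countable $G$, all ghosts are compact if and only if $G$ has property A (\cite{RW}). Osajda's groups thus have non-compact ghosts on $\ell_p$ for $p=2$ and for no other $p\in(1,\infty)$.
\item Theorem \ref{main} and Proposition \ref{converse} leave open whether the Haagerup property implies $\Hp$ for $p\neq2$. A function of the form $\mathcal Lm$ is real analytic on $(0,\infty)$, so it cannot vanish on a half-line unless it vanishes on all of $(0,\infty)$. This is why our method needs information on either the values or the growth of $\psi$. We also do not know whether the $p$-approximation property is the same for all $p\neq2$.
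\end{remarks}

\end{document}
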